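\documentclass[a4paper, 12pt]{amsart}
\usepackage{fullpage}
\usepackage{hyperref, amsmath, amsthm, amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\title{Analytic Well-posedness for the Non-integrable Periodic KP-II Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the KP-II equation on $\T^2$ with dispersion of order $\alpha+1$ in $x$. For $4/3<\alpha\leq 3$ and $s>3/4-\alpha/2$ we prove local well-posedness in $H^{s,0}(\T^2)$ with a real analytic data-to-solution map, together with nonlinear smoothing. The lower bounds on $\alpha$ and on $s$ are both sharp for such a map, up to the endpoints. As a corollary, Bourgain's global well-posedness theorem in $L^2(\T^2)$ extends from $\alpha=2$ to the weakly dispersive range $\alpha>3/2$. For the classical equation we obtain an analytic flow for $s>-1/4$, which answers a question of Herr, Schippa and Tzvetkov. The proof is a differentiation-by-parts, carried out one scale of the resonance function at a time, followed by a contraction in a Bourgain space.
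\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem for the KP-II equation with generalized dispersion,
\begin{align}\label{eq:KP}
\begin{cases}
u_t-|D_x|^\alpha\partial_xu+\partial_x^{-1}\partial_y^2u+\partial_x(u^2)=0\\
u(0)=u_0\in H^{s,0}(\T^2),
\end{cases}
\end{align}
with real data. Here $H^{s,0}$ consists of the distributions with $\widehat f(0,\eta)=0$ for all $\eta$ and
\[
\|f\|_{H^{s,0}}^2=\sum_{\xi\neq0,\,\eta}|\xi|^{2s}|\widehat f(\xi,\eta)|^2<\infty,
\]
and we write $L^2$ for $H^{0,0}$. The case $\alpha=2$ is the classical, completely integrable, equation. No integrable structure is known for other values of $\alpha$.

On $\R^2$, Hadac \cite{Hadac} proved local well-posedness for $4/3<\alpha\leq6$ and $s>\max(1-\frac{3\alpha}4,\frac14-\frac{3\alpha}8)$, and the critical case $\alpha=2$, $s=-1/2$ was reached by Hadac, Herr and Koch \cite{HHK}. On $\T_x\times\R_y$, Gr\"unrock, Panthee and Silva \cite{GPS} treated $\alpha\geq2$ and $s>\max(\frac34-\frac\alpha2,\frac18-\frac\alpha4)$. On $\R_x\times\T_y$, global well-posedness in $L^2$ is due to Molinet, Saut and Tzvetkov \cite{MST} for $\alpha=2$, and to Herr, Schippa and Tzvetkov \cite{HST2} for certain $\alpha<2$.

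Much less is available on $\T^2$. Bourgain \cite{Bourgain} showed that the classical equation is globally well-posed in $L^2$, with an analytic flow. Thirty years later, Herr, Schippa and Tzvetkov \cite{HST} combined decoupling with short-time $X^{s,b}$ spaces to prove local well-posedness for $\alpha=2$ and $s>-1/90$. Their data-to-solution map is only known to be continuous. They note that it cannot be $C^3$ for $s<-1/4$, and they leave open its regularity in Sobolev spaces of negative order. We know of no $L^2$ result on $\T^2$ for any $\alpha<2$.

The obstacle is the $High\times Low$ interaction. If waves with $x$-frequencies $N\gg M$ interact, the resonance function may be as small as $MN^\alpha$. The space $X^{s,1/2}$ then recovers only $N^{\alpha/2}$, while the nonlinearity loses $N$. This leaves no room when $\alpha=2$, and it is a genuine loss when $\alpha<2$. Setting
\[
s_\alpha:=\frac34-\frac\alpha2,
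\]
we show that the problem is nevertheless semilinear above $s_\alpha$.

\begin{theorem}\label{thm:main}
Let $4/3<\alpha\leq3$, $s>s_\alpha$ and $R>0$. There are $T=T(\alpha,s,R)>0$ and a real analytic Lipschitz map
\[
\Phi:\{u_0\in H^{s,0}(\T^2)\text{ real}:\|u_0\|_{H^{s,0}}<R\}\to C([-T,T];H^{s,0}(\T^2))
\]
such that, whenever $u_0$ is smooth, $\Phi(u_0)$ is the unique smooth solution of \eqref{eq:KP}.
\end{theorem}

Smooth data are dense, so $\Phi(u_0)$ is the unique limit of smooth solutions. This is the notion of well-posedness used in \cite{HST}. Taking $\alpha=2$ answers the question raised there, except at the point $s=-1/4$.

\begin{corollary}\label{cor:classical}
The classical KP-II equation is locally well-posed in $H^{s,0}(\T^2)$ for $s>-1/4$, and its data-to-solution map is real analytic.
\end{corollary}

Since $s_\alpha<0$ exactly when $\alpha>3/2$, conservation of mass gives a global result.

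\begin{corollary}\label{cor:global}
Let $3/2<\alpha\leq3$. Then \eqref{eq:KP} is globally well-posed in $L^2(\T^2)$. For every $T>0$ the data-to-solution map is real analytic from $L^2$ to $C([-T,T];L^2)$, and smooth data give global smooth solutions.
\end{corollary}

The nonlinear part of the solution is also smoother than the data. We write $S(t)$ for the linear group.

\begin{theorem}\label{thm:smoothing}
In the setting of Theorem \ref{thm:main} there is $\gamma=\gamma(\alpha,s)>0$ such that
\[
\|\Phi(u_0)-S(t)u_0\|_{C([-T,T];H^{s+\gamma,0})}\leq C(R).
\]
\end{theorem}

Neither of the lower bounds in Theorem \ref{thm:main} can be lowered.

\begin{theorem}\label{thm:sharp}
Let $1<\alpha\leq3$, $s\in\R$ and $T>0$. Let $\Phi$ map a neighborhood of $0$ in real $H^{s,0}$ to $C([-T,T];H^{s,0})$, and send smooth data to smooth solutions of \eqref{eq:KP}.
\begin{itemize}
\item[I)] If $s<s_\alpha$, then $\Phi$ is not $C^3$.
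\item[II)] If $\alpha<4/3$, then $\Phi$ is not $C^2$, whatever the value of $s$.
\end{itemize}
\end{theorem}

In particular, Bourgain's theorem, with its analytic flow on $L^2$, holds for $3/2<\alpha\le 3$ and fails for $1<\alpha<3/2$. We make no claim about the endpoints $s=s_\alpha$ and $\alpha=4/3$, nor about merely continuous dependence below the thresholds. The example behind part I is essentially that of Takaoka and Tzvetkov; see the appendix of \cite{GPS}, and \cite{HST} for $\alpha=2$ on $\T^2$.

Our strategy comes from McConnell's work \cite{McConnell} on the non-integrable fifth order KdV, where the $High\times Low$ interaction also loses more than $X^{s,1/2}$ can recover. He differentiates by parts in the manner of \cite{Shatah, BIT}, shows that the worst resonant terms cancel by symmetry, and solves the resulting equation by a contraction in a Bourgain space. For \eqref{eq:KP}, differentiation-by-parts produces a cubic term of size $N^{2-\alpha}$, and a cancellation reduces it to $N^{1-\alpha}$. Four applications of an $L^4$ Strichartz estimate, each losing $N^{1/8}$, then give the condition $1-\alpha+\frac12-2s<0$, that is, $s>s_\alpha$.

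A single differentiation-by-parts leaves non-resonant cubic terms which do not cancel, and each repetition gains very little when $\alpha$ is near $4/3$. We therefore remove the quadratic interactions continuously, in decreasing order of the resonance function. With this ordering every cubic term has the larger of its two resonance functions as a denominator, and the cubic symbol is antisymmetric in these two. The cancellation then holds on and off the resonant set.

Normal forms have been realized as flows before, for instance by Hunter and Ifrim \cite{HI}, and infinite iterations appear in \cite{GKO, CCR}. Removing interactions in decreasing order of their energy gap is the principle of the flow equations of G{\l}azek and Wilson \cite{GW} and Wegner \cite{Wegner}. Our Strichartz estimate extends that of \cite{HST} to general $\alpha$ and to wide ranges of $y$-frequencies. Like theirs, it rests on the decoupling theorem of Guth, Maldague and Oh \cite{GMO}.

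Section \ref{sec:notation} sets up the function spaces, and Section \ref{sec:symbol} contains two facts about the resonance function. In Section \ref{sec:reductions} we derive the equation that we actually solve and exhibit the cancellation. Section \ref{sec:duhamel} estimates this equation and proves Theorem \ref{thm:main} and Corollary \ref{cor:global}. Theorems \ref{thm:smoothing} and \ref{thm:sharp} are proved in Sections \ref{sec:smoothing} and \ref{sec:sharp}, and the Strichartz estimate in the appendix.

\section{Notation \& Background}\label{sec:notation}
Frequencies are written $k=(\xi,\eta)\in\Z^2$, always with $\xi\neq0$, and we call $v(k)=\eta/\xi$ the \textit{slope} of $k$. A multilinear symbol is taken to be zero whenever one of its frequencies, including an intermediate one, has $\xi=0$. Factors of $2\pi$ are suppressed. Put
\[
\omega(k)=\xi|\xi|^\alpha-\frac{\eta^2}{\xi},\qquad L=i\omega(D),\qquad S(t)=e^{tL},\qquad Q(f,g)=-\partial_x(fg),
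\]
so that \eqref{eq:KP} reads $(\partial_t-L)u=Q(u,u)$. A \textit{smooth} solution is one in $C([-T,T];C^\infty(\T^2))$. Such solutions are unique, by the $L^2$ energy estimate for their difference. We allow complex valued functions, in order to use Cauchy's estimates for bounded holomorphic maps between Banach spaces.

Through Section \ref{sec:smoothing} we fix $4/3<\alpha\leq3$ and $s>s_\alpha$. The letter $c$ denotes a positive constant that depends only on $\alpha$ and $s$ and may shrink from line to line. We also fix $\varepsilon>0$, sufficiently small in terms of $\alpha$ and $s$.

With $\widetilde u(\tau,k)$ the space-time Fourier transform, let
\[
\|u\|_{X^{s,b}}=\||\xi|^s\langle\tau-\omega(k)\rangle^b\widetilde u\|_{\ell^2_kL^2_\tau},\qquad
\|u\|_{Y^s}=\||\xi|^s\widetilde u\|_{\ell^2_kL^1_\tau}.
\]
The second norm controls $C_tH^{s,0}$. We use the bilinear pairing $\langle u,\varphi\rangle=\int u\varphi\,dx\,dy\,dt$, under which $X^{s,-b}$ is the dual of $X^{-s,b}$. Fix $\psi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$.

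\begin{lemma}[\cite{GTV}]\label{lem:linear}
Let $0\leq b'<\frac12<b\leq1-b'$ and $0<T\leq1$. Then
\[
\|\psi(t)S(t)f\|_{X^{s,b}}\lesssim\|f\|_{H^{s,0}},\qquad
\Big\|\psi(t/T)\int_0^tS(t-t')F(t')\,dt'\Big\|_{X^{s,b}}\lesssim T^{1-b-b'}\|F\|_{X^{s,-b'}}.
\]
\end{lemma}

For dyadic $N\geq1$ and an interval $I$, let $P_N$ be the Fourier projection to $N\leq|\xi|<2N$, and let $P_{N,I}$ be its further restriction to $v(k)\in I$. The following estimate is proved in the appendix.

\begin{proposition}\label{prop:strichartz}
If $I$ has length $W\geq1$, then for every $\varepsilon>0$
\[
\|S(t)P_{N,I}f\|_{L^4([0,1]\times\T^2)}\lesssim_\varepsilon N^{1/8}(NW)^\varepsilon\|P_{N,I}f\|_{L^2}.
\]
\end{proposition}

For dyadic $W\geq1$ let $\mathcal I_W=\{[jW,(j+1)W):j\in\Z\}$. Let $u^\sharp$ be the function with space-time Fourier transform $|\widetilde u|$, and set
\[
[u]_{N,W}=\Big(\sum_{I\in\mathcal I_W}\|P_{N,I}u^\sharp\|_{L^4(\R\times\T^2)}^4\Big)^{1/4}.
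\]
Since $\|u^\sharp\|_{L^4}^2=\||\widetilde u|*|\widetilde u|\|_{L^2}$, this quantity is increasing in $|\widetilde u|$, and
\begin{equation}\label{eq:positivity}
[u]_{N,W}\leq\|P_Nu^\sharp\|_{L^4}.
\end{equation}
We measure solutions in a Banach space $E$, and test functions in a family of Banach spaces $F_\lambda$, $\lambda\geq2$:
\begin{align*}
\|u\|_E&=\|u\|_{Y^s}+\sup_{N,W}\frac{N^s[u]_{N,W}}{N^{1/8}(NW)^\varepsilon},\\
\|\varphi\|_{F_\lambda}&=\|\varphi\|_{Y^{-s}}+\sup_{N,W}\frac{N^{-s}[\varphi]_{N,W}}{\ell_\lambda(N)(NW)^\varepsilon},\qquad
\ell_\lambda(N)=\big(N+(\lambda/N)^{1/\alpha}\big)^{1/8}.
\end{align*}
The norms $F_\lambda$ are equivalent to each other and decrease as $\lambda$ grows. By Cauchy-Schwarz in $\tau$, and by the usual transfer principle applied to Proposition \ref{prop:strichartz} on each unit time interval,
\begin{equation}\label{eq:embedding}
\|u\|_E\lesssim\|u\|_{X^{s,b}},\qquad\|\varphi\|_{F_\lambda}\lesssim\|\varphi\|_{X^{-s,b}}\qquad(b>1/2),
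\end{equation}
uniformly in $\lambda$.

The bilinear operator with symbol $m$ is given by $\widehat{\Pi(f,g)}(k)=\sum_{k_1+k_2=k}m(k_1,k_2)\widehat f(k_1)\widehat g(k_2)$, and similarly for trilinear operators.

\begin{lemma}\label{lem:bernstein}
Let $N_0,N_1,N_2,V\geq1$ be dyadic and $M=\min(N_0,N_1,N_2)$. Suppose that $\Pi$ has symbol bounded by $1$ and supported where $N_0\leq|\xi|<2N_0$, $N_j\leq|\xi_j|<2N_j$, and the slopes of $k,k_1,k_2$ are within $V$ of each other. Then
\begin{align}
\|\Pi(f,g)\|_{L^2(\T^2)}&\lesssim MV^{1/2}\|f\|_{L^2}\|g\|_{L^2},\label{eq:bern1}\\
\|\Pi(f,g)\|_{Y^0}&\lesssim MV^{1/2}\|f\|_{Y^0}\|g\|_{Y^0},\label{eq:bern2}\\
\|\Pi(f,g)^\sharp\|_{L^4}&\lesssim MV^{1/2}[f]_{N_1,V}\|g\|_{Y^0}\qquad\text{if }N_1\geq N_2.\label{eq:bern3}
\end{align}
\end{lemma}
\begin{proof}
We may assume that $f$ and $g$ have non-negative Fourier transforms. For $J\in\mathcal I_V$ put
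\[
f_J=P_{N_1,3J}f,\qquad g_J=P_{N_2,3J}g,\qquad h_J=P_{N_0,J}(f_Jg_J).
\]
The transform of $\Pi(f,g)$ is dominated by that of $\sum_Jh_J$. One of $f_J,g_J,h_J$ has $x$-frequency $M$, so its spatial Fourier support has $O(M^2V)$ points. By Hausdorff-Young, the projection to such a set maps $L^p(\T^2)$ to $L^q(\T^2)$ with norm $O(MV^{1/2})$ whenever $1\leq p\leq2\leq q$ and $\frac1p-\frac1q=\frac12$.

Using $(p,q)=(2,\infty)$ on an input, or $(1,2)$ on the output, gives $\|h_J\|_{L^2}\lesssim MV^{1/2}\|f_J\|_{L^2}\|g_J\|_{L^2}$. Summing in $J$ proves \eqref{eq:bern1}. Applying \eqref{eq:bern1} to the sequences $\|\widetilde f(\cdot,k)\|_{L^1}$ and $\|\widetilde g(\cdot,k)\|_{L^1}$ proves \eqref{eq:bern2}.

If $N_1\geq N_2$, then $M\in\{N_0,N_2\}$. Using $(2,\infty)$ on $g_J$, or $(\frac43,4)$ on $h_J$, gives
\[
\|h_J\|_{L^4}\lesssim MV^{1/2}\|f_J\|_{L^4}\|g_J\|_{L^\infty_tL^2}\lesssim MV^{1/2}\|f_J\|_{L^4}\|g_J\|_{Y^0}.
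\]
Now \eqref{eq:bern3} follows from H\"older's inequality in $J$ and the bound
\[
\Big\|\sum_Jh_J\Big\|_{L^4}\lesssim\Big(\sum_J\|h_J\|_{L^4}^{4/3}\Big)^{3/4},
\]
which is proved as in \cite[Lemma 6.1]{TVV}. Namely, for $J=[jV,(j+1)V)$ let $m_J$ be a fixed bump function of $\big(\frac{\xi}{N_0},\frac{\eta-jV\xi}{N_0V}\big)$, supported where $|\xi|\sim N_0$ and equal to $1$ on the support of $P_{N_0,J}$. The $m_J$ have bounded overlap, and their kernels are bounded in $L^1$. So $(h_J)\mapsto\sum m_J(D)h_J$ is bounded from $\ell^2L^2$ to $L^2$ and from $\ell^1L^\infty$ to $L^\infty$, and we interpolate.
\end{proof}

\section{Symbol Analysis}\label{sec:symbol}
For $k=k_1+k_2$ the resonance function is
\begin{equation}\label{eq:Omega}
\begin{split}
\Omega(k_1,k_2)&:=\omega(k)-\omega(k_1)-\omega(k_2)\\
&=\big(\xi|\xi|^\alpha-\xi_1|\xi_1|^\alpha-\xi_2|\xi_2|^\alpha\big)+\frac{(\eta_1\xi_2-\eta_2\xi_1)^2}{\xi\xi_1\xi_2}.
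\end{split}
\end{equation}
The two terms have the same sign. This is the well-known feature of KP-II behind our first proposition.

\begin{proposition}\label{prop:vertex}
Let $N$ and $M$ be the largest and the smallest of $|\xi|,|\xi_1|,|\xi_2|$, and suppose that $|\Omega(k_1,k_2)|\leq2\lambda$. Then $MN^\alpha\lesssim\lambda$, and the slopes of $k,k_1,k_2$ differ by $O((\lambda/M)^{1/2})$.
\end{proposition}
\begin{proof}
Both terms in \eqref{eq:Omega} are symmetric in $(k_1,k_2,-k)$ and odd, so we may assume that $\xi_1\geq\xi_2>0$. The first term is then $(\alpha+1)\int_0^{\xi_2}((\xi_1+t)^\alpha-t^\alpha)\,dt\sim MN^\alpha$, and the second is non-negative. If $k',k'',k'''$ are the three frequencies in any order, the second term equals
\[
\Big|\frac{\xi'\xi''}{\xi'''}\Big|\,(v(k')-v(k''))^2\geq\frac M2(v(k')-v(k''))^2.\qedhere
\]
\end{proof}

The next proposition says that the resonance function of a high and a low frequency changes little when a second low frequency is added to the high one.

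\begin{proposition}\label{prop:second}
Let $N=|\xi_3|$, $|\xi_1|,|\xi_2|\leq N/4$ and $\lambda\leq N^{\alpha+1}$. Suppose that $|\Omega(k_1,k_2+k_3)|\leq2\lambda$ and $|\Omega(k_2,k_3)|\leq2\lambda$. Then $|\xi_1|+|\xi_2|\lesssim\lambda N^{-\alpha}$, and
\[
\Delta:=\Omega(k_1,k_2+k_3)-\Omega(k_1,k_3)=\Omega(k_2,k_1+k_3)-\Omega(k_2,k_3)
\]
satisfies $|\Delta|\lesssim\lambda^2N^{-\alpha-1}$.
\end{proposition}
\begin{proof}
The first claim follows from Proposition \ref{prop:vertex}. Both expressions for $\Delta$ equal
\[
\omega(k_1+k_2+k_3)-\omega(k_1+k_3)-\omega(k_2+k_3)+\omega(k_3).
\]
The substitution $\eta\mapsto\eta-a\xi$, $a\in\R$, changes $\omega$ by a linear function and preserves differences of slopes. Allowing real $\eta$, we may therefore assume that $\eta_3=0$. Proposition \ref{prop:vertex} gives
\[
|\eta_2|\lesssim(|\xi_2|\lambda)^{1/2}\lesssim\lambda N^{-\alpha/2},\qquad|v(k_2+k_3)|\lesssim\lambda N^{-\alpha/2-1}\leq N^{\alpha/2},
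\]
and then $|\eta_1|\lesssim(|\xi_1|\lambda)^{1/2}+|\xi_1|N^{\alpha/2}\lesssim\lambda N^{-\alpha/2}$. On the parallelogram $k_3+[0,1]k_1+[0,1]k_2$ we thus have $|\xi|\sim N$ and $|\eta|\lesssim N^{1+\alpha/2}$, so that
\[
|\partial_\xi^2\omega|\lesssim N^{\alpha-1},\qquad|\partial_\xi\partial_\eta\omega|\lesssim N^{\alpha/2-1},\qquad|\partial_\eta^2\omega|\lesssim N^{-1}.
\]
Since $\Delta$ is the average of $D^2\omega[k_1,k_2]$ over this parallelogram, each of its terms is $O(\lambda^2N^{-\alpha-1})$.
\end{proof}

\section{Reductions}\label{sec:reductions}
In this section we construct a change of variables $u=\Psi_\infty(w)$ and find the equation \eqref{eq:w} for $w$.

\subsection{Differentiation-by-Parts at One Scale}
Fix a real even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $\lambda\geq2$ define symmetric bilinear operators by their symbols,
\[
Q_\lambda:\ -i\xi\,\chi(\Omega/\lambda),\qquad\qquad B_\lambda:\ -\frac\xi\lambda\,\chi'(\Omega/\lambda).
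\]
Thus $Q_\lambda$ is the part of the nonlinearity with $|\Omega|\lesssim\lambda$. The symbol of $\lambda\partial_\lambda Q_\lambda$ is $-i\Omega$ times that of $B_\lambda$, which gives the differentiation-by-parts identity
\begin{equation}\label{eq:dbp}
(\lambda\partial_\lambda Q_\lambda)(u,u)=(\partial_t-L)B_\lambda(u,u)-2B_\lambda\big(u,(\partial_t-L)u\big).
\end{equation}
The usual boundary term, with symbol $\xi(1-\chi(\Omega/K))/\Omega$, is $\int_K^\infty B_\lambda\frac{d\lambda}\lambda$.

\begin{lemma}\label{lem:fixedtime}
The operators $B_\lambda$ and $Q_\lambda$ take values in functions with $x$-frequencies $O(\lambda^{1/\alpha})$, and
\[
\|B_\lambda(f,g)\|_{H^{s,0}}+\lambda^{-1}\|Q_\lambda(f,g)\|_{H^{s,0}}\lesssim\lambda^{-c}\|f\|_{H^{s,0}}\|g\|_{H^{s,0}}.
\]
\end{lemma}
\begin{proof}
Localize the output and the inputs to dyadic $x$-frequencies $N_0,N_1,N_2$, with maximum $N$ and minimum $M$. By Proposition \ref{prop:vertex}, only the $O(\log^3\lambda)$ triples with $MN^\alpha\lesssim\lambda$ contribute, and Lemma \ref{lem:bernstein} applies with a dyadic $V\sim(\lambda/M)^{1/2}$. Note that $N\lesssim V^{2/\alpha}$ and $\lambda\lesssim V^4$.

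Let $\sigma=\max(0,-s)<3/4$. We have $1+\sigma<3\alpha/4$. For $s\geq0$ this is the hypothesis $\alpha>4/3$, and for $s<0$ it follows from $1+\sigma<\frac\alpha2+\frac14$. As $N_0\lesssim N_1N_2$, we get
\begin{equation}\label{eq:numerology}
\frac{N_0}\lambda\,MV^{1/2}\Big(\frac{N_0}{N_1N_2}\Big)^s\Big(\frac N{N_0}\Big)^{1/8}
\lesssim\frac{N_0^{7/8-\sigma}N^{1/8+2\sigma}}{V^{3/2}}
\lesssim\frac{N^{1+\sigma}}{V^{3/2}}\lesssim\lambda^{-c}.
\end{equation}
The symbols of $B_\lambda$ and $\lambda^{-1}Q_\lambda$ are $O(N_0/\lambda)$, so \eqref{eq:bern1} finishes the proof. The factor $(N/N_0)^{1/8}$ is included for later use.
\end{proof}

\subsection{The Change of Variables}
Given $\rho>0$, choose $K=K(\rho)\geq2$ so large that $\rho K^{-c}$ is small. For $\|w\|_{H^{s,0}}<\rho$ consider the ordinary differential equation
\begin{equation}\label{eq:flow}
\lambda\partial_\lambda u^\lambda=B_\lambda(u^\lambda,u^\lambda),\qquad u^K=w.
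\end{equation}
By Lemma \ref{lem:fixedtime}, $\int_K^\infty\|B_\lambda\|\frac{d\lambda}\lambda\lesssim K^{-c}$. Picard iteration therefore gives a solution $u^\lambda=\Psi_\lambda(w)$ for $K\leq\lambda\leq\infty$, with $\|u^\lambda\|_{H^{s,0}}\leq2\|w\|_{H^{s,0}}$. The maps $\Psi_\lambda$ are holomorphic, and they converge uniformly to $\Psi_\infty$. Solving \eqref{eq:flow} backwards from $\lambda=\infty$ gives a holomorphic map $\Theta$ with
\[
\Psi_\infty(\Theta(u_0))=u_0,\qquad\|\Theta(u_0)\|_{H^{s,0}}\leq2\|u_0\|_{H^{s,0}},\qquad\text{for }\|u_0\|_{H^{s,0}}<\rho/2.
\]
Let $U_\lambda=U_\lambda(w)$ be the linearized flow,
\[
\lambda\partial_\lambda U_\lambda=2B_\lambda(u^\lambda,U_\lambda\,\cdot\,),\qquad U_K=\mathrm{Id}.
\]
The operators $U_\lambda^{\pm1}$ have norm at most $2$ on $H^{s,0}$. Finally, define
\begin{align*}
C_\lambda(f)&=2B_\lambda\big(f,Q_\lambda(f,f)\big)-2Q_\lambda\big(f,B_\lambda(f,f)\big),\\
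G_\lambda(w)&=U_\lambda(w)^{-1}C_\lambda(\Psi_\lambda(w)),
\end{align*}
and consider the equation
\begin{equation}\label{eq:w}
(\partial_t-L)w=\mathcal N(w):=Q_K(w,w)-\int_K^\infty G_\lambda(w)\frac{d\lambda}\lambda.
\end{equation}
All of these maps commute with translations of $\T^2$ and with complex conjugation.

\begin{lemma}\label{lem:rewrite}
Let $w\in C([-T,T];C^\infty(\T^2))$ satisfy $\|w(t)\|_{H^{s,0}}<\rho$. Then the integral in \eqref{eq:w} converges in $C([-T,T];H^{s,0})$. If $w$ solves \eqref{eq:w}, then $u=\Psi_\infty(w)$ is a smooth solution of $(\partial_t-L)u=Q(u,u)$.
\end{lemma}
\begin{proof}
The map $h\mapsto w(t,\cdot+h)$ is smooth from $\R^2$ to $H^{s,0}$. The $\Psi_\lambda$ commute with translations, and by Cauchy's estimates their derivatives of each order are bounded uniformly in $\lambda$ on smaller balls. Hence $u^\lambda=\Psi_\lambda(w)$ is bounded in $C([-T,T];C^\infty)$, uniformly in $\lambda\in[K,\infty]$.

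On the support of the symbol of $C_\lambda$ one of the two resonance functions has size at least $\lambda$, so some input has $|k_j|\gtrsim\lambda^{1/4}$. It follows that $C_\lambda(u^\lambda)$, and with it $G_\lambda(w)$, is $O(\lambda^{-1})$ in $C_tH^{s,0}$. This proves the first claim.

If $w$ solves \eqref{eq:w}, then $w$ and all the $u^\lambda$ lie in $C^1_tH^{s,0}$. Put
\[
R^\lambda=(\partial_t-L)u^\lambda-Q_\lambda(u^\lambda,u^\lambda).
\]
By \eqref{eq:flow} and \eqref{eq:dbp},
\[
\lambda\partial_\lambda R^\lambda=2B_\lambda\big(u^\lambda,(\partial_t-L)u^\lambda\big)-2Q_\lambda\big(u^\lambda,B_\lambda(u^\lambda,u^\lambda)\big)=2B_\lambda(u^\lambda,R^\lambda)+C_\lambda(u^\lambda).
\]
Equation \eqref{eq:w} says that $R^K=-\int_K^\infty G_\mu\frac{d\mu}\mu$. By variation of constants,
\[
R^\lambda=-U_\lambda\int_\lambda^\infty G_\mu(w)\frac{d\mu}\mu\longrightarrow0\qquad\text{as }\lambda\to\infty.
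\]
Since $u^\lambda\to u$ in $C_tC^\infty$, we also have $R^\lambda\to(\partial_t-L)u-Q(u,u)$ in the sense of distributions.
\end{proof}

\subsection{Cancellation in the Cubic Term}
Write $k=k_1+k_2+k_3$ and $k_*=k_2+k_3$. The operator $C_\lambda$ has symbol
\[
m(k_1,k_2,k_3)=\frac{2i\xi\xi_*}\lambda\,\mathcal W\Big(\frac{\Omega(k_1,k_*)}\lambda,\frac{\Omega(k_2,k_3)}\lambda\Big),\qquad\mathcal W(p,q)=\chi'(p)\chi(q)-\chi(p)\chi'(q).
\]
It is largest in the $High\times Low\times Low$ region
\[
\mathcal H=\big\{|\xi_1|,|\xi_2|\leq|\xi_3|/4,\ \lambda\leq|\xi_3|^{\alpha+1}\big\}
\]
and in the disjoint region $\mathcal H'$ obtained by exchanging $k_2$ and $k_3$. There we use that $\mathcal W$ is antisymmetric.

\begin{lemma}\label{lem:cancel}
We have $C_\lambda(f)=\mathcal T(f,f,f)$, where $\mathcal T$ has symbol $m'+m''$ with the following properties.
\begin{itemize}
\item[I)] $m'$ vanishes on $\mathcal H\cup\mathcal H'$ and satisfies $|m'|\lesssim|\xi\xi_*|/\lambda$. On its support, $|\Omega(k_1,k_*)|\leq2\lambda$ and $|\Omega(k_2,k_3)|\leq2\lambda$.
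\item[II)] $m''$ is supported in $\mathcal H$ and satisfies $|m''|\lesssim|\xi_3|^{1-\alpha}$.
\end{itemize}
On the support of either symbol, the frequencies $\xi,\xi_1,\xi_2,\xi_3$ are $O(\lambda)$ and the slopes of $k,k_1,k_2,k_3$ differ by $O(\lambda^{1/2})$.
\end{lemma}
\begin{proof}
The symbol $m$ is symmetric in $k_2,k_3$, and the region $\mathcal H$ is symmetric in $k_1,k_2$. We may thus take
\[
m'=m\,1_{(\mathcal H\cup\mathcal H')^c},\qquad m''=\big(m(k_1,k_2,k_3)+m(k_2,k_1,k_3)\big)1_{\mathcal H}.
\]
Part I is then clear, and the last assertion follows from Proposition \ref{prop:vertex}.

Suppose that $m''\neq0$. The hypotheses of Proposition \ref{prop:second} hold either as stated or with $k_1$ and $k_2$ exchanged, and its conclusions are symmetric under this exchange. With $p=\Omega(k_1,k_*)/\lambda$, $q=\Omega(k_2,k_3)/\lambda$ and $N=|\xi_3|$,
\[
m''=\frac{2i\xi}\lambda\Big((\xi_2+\xi_3)\,\mathcal W(p,q)+(\xi_1+\xi_3)\,\mathcal W\Big(q+\frac\Delta\lambda,\,p-\frac\Delta\lambda\Big)\Big).
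\]
Since $\mathcal W(q,p)=-\mathcal W(p,q)$ and $\mathcal W$ is Lipschitz,
\[
|m''|\lesssim\frac N\lambda\Big(|\xi_1|+|\xi_2|+\frac{N|\Delta|}\lambda\Big)\lesssim N^{1-\alpha}.\qedhere
\]
\end{proof}

\section{Duhamel Estimates \& Proof of Theorem \ref{thm:main}}\label{sec:duhamel}
We first show that the flow \eqref{eq:flow} and its transpose preserve the Strichartz bounds. Define $B_\lambda^T$ by $\langle B_\lambda(f,g),\varphi\rangle=\langle g,B_\lambda^T(f,\varphi)\rangle$.

\begin{lemma}[Boundary Terms]\label{lem:boundary}
For $\lambda\geq2$,
\[
\|B_\lambda(f,g)\|_E\lesssim\lambda^{-c}\|f\|_E\|g\|_E,\qquad\|B_\lambda^T(f,\varphi)\|_{F_\lambda}\lesssim\lambda^{-c}\|f\|_E\|\varphi\|_{F_\lambda}.
\]
\end{lemma}
\begin{proof}
Localize as in the proof of Lemma \ref{lem:fixedtime}. In the form $\langle B_\lambda(f,g),\varphi\rangle$, let $\varphi,g,f$ have $x$-frequencies $N_0,N_1,N_2$ respectively. For both operators the symbol is $O(N_0/\lambda)$ and the Sobolev weights produce the factor $(N_0/(N_1N_2))^s$. The $Y^{\pm s}$ parts of the norms are therefore handled by \eqref{eq:bern2} and \eqref{eq:numerology}.

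For the $L^4$ parts we use \eqref{eq:positivity} and \eqref{eq:bern3}, placing the input of larger frequency in $L^4$. This input has frequency $\sim N$, and it costs a factor $(NV)^\varepsilon\lesssim\lambda^{2\varepsilon}$ besides its Strichartz constant. For $B_\lambda$, the ratio of the Strichartz constants of this input and of the output is $\sim(N/N_0)^{1/8}$, which is accounted for in \eqref{eq:numerology}.

For $B_\lambda^T$ the output has frequency $N_1$, and the input placed in $L^4$ has Strichartz constant $O(\ell_\lambda(N))$. It suffices to check that $\ell_\lambda(N)\lesssim\ell_\lambda(N_1)$. This is clear if $N_1\sim N$. Otherwise $N_1=M$, and then $N+(\lambda/N)^{1/\alpha}\lesssim(\lambda/N_1)^{1/\alpha}$ because $MN^\alpha\lesssim\lambda$. As $\varepsilon$ is small, we may sum over the dyadic triples.
\end{proof}

The next estimate is the one which determines $s_\alpha$.

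\begin{lemma}[Main Terms]\label{lem:main}
For $\lambda\geq2$,
\[
|\langle C_\lambda(u),\varphi\rangle|\lesssim\lambda^{-c}\|u\|_E^3\|\varphi\|_{F_\lambda}.
\]
\end{lemma}
\begin{proof}
Put $s_0=\min(s,\frac1{10})$, $a=\frac18-s_0>0$ and $\delta=s_0-s_\alpha$. Then $\delta>0$ because $s_\alpha<\frac1{12}$, and
\begin{equation}\label{eq:exponents}
\tfrac98+s_0+3a-\alpha=-2\delta.
\end{equation}
We use Lemma \ref{lem:cancel}. Localize $\xi,\xi_1,\xi_2,\xi_3,\xi_*$ to dyadic sizes $N_0,N_1,N_2,N_3,N_*$. There are $O(\log^5\lambda)$ choices. Let $\mu$ be the supremum of $|m'|$, or of $|m''|$, on such a block.

The four slopes are within $W$ of each other for a dyadic $W\sim\lambda^{1/2}$. Replace every Fourier transform by its absolute value, decompose the slopes into the intervals of $\mathcal I_W$, and apply H\"older's inequality, first in space-time and then over the intervals. The contribution of the block is at most a constant times
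\[
\mu\,[\varphi]_{N_0,W}\prod_{j=1}^3[u]_{N_j,W}\lesssim\lambda^{8\varepsilon}\,\Gamma\,\|u\|_E^3\|\varphi\|_{F_\lambda},\qquad\Gamma:=\mu\,N_0^{s_0}\ell_\lambda(N_0)(N_1N_2N_3)^a.
\]
Here we used $N_0\lesssim N_1N_2N_3$ to lower $s$ to $s_0$. It remains to show that $\Gamma\lesssim\lambda^{-2\delta/(\alpha+1)}$. We will use the following observation: if $N_0\lesssim M\lesssim N$ and $\lambda\lesssim MN^\alpha$, then
\begin{equation}\label{eq:output}
N_0^{1+s_0}\ell_\lambda(N_0)\lesssim M^{1+s_0}N^{1/8}.
\end{equation}
Indeed, $\ell_\lambda(N_0)\lesssim N^{1/8}(M/N_0)^{1/(8\alpha)}$ and $1+s_0>1/4$. Let $c_0>0$ be a small constant.

\textbf{Case I, the symbol $m''$:} Let $N=N_3\sim N_0$. Then
\begin{equation}\label{eq:generic}
N_0,N_1,N_2,N_3\lesssim N,\qquad\lambda\lesssim N^{\alpha+1},\qquad\mu\lesssim N_0N^{-\alpha}.
\end{equation}
By \eqref{eq:output} with $M=N$, and by \eqref{eq:exponents},
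\[
\Gamma\lesssim N^{-\alpha}N^{9/8+s_0}N^{3a}=N^{-2\delta}\lesssim\lambda^{-2\delta/(\alpha+1)}.
\]

\textbf{Case II, the symbol $m'$ with $\lambda\geq c_0N_*^{\alpha+1}$:} Let $N=(\lambda/N_*)^{1/\alpha}$, so that $N\gtrsim N_*$. Consider either of the triples $(k,k_1,k_*)$ and $(k_*,k_2,k_3)$. Either all of its $x$-frequencies are $O(N_*)$, or $\xi_*$ is the smallest and Proposition \ref{prop:vertex} bounds the other two by $O(N)$. Moreover, $\lambda=N_*N^\alpha\lesssim N^{\alpha+1}$ and $\mu\lesssim N_0N_*/\lambda=N_0N^{-\alpha}$. So \eqref{eq:generic} holds again, and we conclude as in Case I.

\textbf{Case III, the symbol $m'$ with $\lambda<c_0N_*^{\alpha+1}$:} Let $N=N_*$ and $M=\lambda N^{-\alpha}<c_0N$. By Proposition \ref{prop:vertex}, the smallest $x$-frequency in each of the two triples is $O(M)$. For $c_0$ small it is therefore not $\xi_*$, and the remaining frequency of the triple is comparable to $\xi_*$.

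If the smallest frequency of the first triple were $\xi_1$, we would be in $\mathcal H\cup\mathcal H'$, where $m'=0$. Hence
\[
N_0\lesssim M,\qquad N_1N_2N_3\lesssim MN^2,\qquad\mu\lesssim N_0M^{-1}N^{1-\alpha}.
\]
By \eqref{eq:output} and \eqref{eq:exponents},
\[
\Gamma\lesssim M^{-1}N^{1-\alpha}\cdot M^{1+s_0}N^{1/8}\cdot M^aN^{2a}=(M/N)^{1/8}N^{-2\delta}\lesssim\lambda^{-2\delta/(\alpha+1)}.\qedhere
\]
\end{proof}

We can now estimate the nonlinearity of \eqref{eq:w}, which acts on a function of $(t,x,y)$ at each fixed time.

\begin{proposition}\label{prop:nonlinearity}
There are $0<b'<\frac12<b$ with $b+b'<1$, depending only on $\alpha$ and $s$, for which the following holds. Given $r>0$, let $\rho$ be a large multiple of $r$ and let $K=K(\rho)$ be large. Then on the ball $\|w\|_{X^{s,b}}<r$ we have
\begin{equation}\label{eq:G}
\|G_\lambda(w)\|_{X^{s,-b'}}\lesssim_r\lambda^{-c},\qquad\lambda\geq K,
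\end{equation}
and $\mathcal N$ is a bounded holomorphic map from this ball to $X^{s,-b'}$.
\end{proposition}
\begin{proof}
For now let $b>1/2$ be arbitrary. The constant $c$ below does not depend on it. By \eqref{eq:embedding} we may choose $\rho$ so that $\|w\|_E$ and $\sup_t\|w(t)\|_{H^{s,0}}$ are less than $\rho/2$. By Lemma \ref{lem:boundary}, for $K$ large we can also solve \eqref{eq:flow} in $E$. By uniqueness, the solution is $u^\lambda(t)=\Psi_\lambda(w(t))$. Thus $\|u^\lambda\|_E\leq\rho$ for all $\lambda$.

Given $\varphi\in X^{-s,b}$, let $\varphi^\lambda(t)$ be the image of $\varphi(t)$ under the transpose of $U_\lambda(w(t))^{-1}$. Then
\[
\varphi^\lambda=\varphi-2\int_K^\lambda B_\mu^T(u^\mu,\varphi^\mu)\frac{d\mu}\mu.
\]
On bounded ranges of $\lambda$ this is a linear equation in the Banach space $F_K$. Since $\|\cdot\|_{F_\lambda}\leq\|\cdot\|_{F_\mu}$ for $\mu\leq\lambda$, Lemma \ref{lem:boundary} gives
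\[
\|\varphi^\lambda\|_{F_\lambda}\lesssim\|\varphi\|_{X^{-s,b}}+\rho\int_K^\lambda\mu^{-c}\|\varphi^\mu\|_{F_\mu}\frac{d\mu}\mu.
\]
By Gronwall's inequality, $\|\varphi^\lambda\|_{F_\lambda}\lesssim\|\varphi\|_{X^{-s,b}}$. As $\langle G_\lambda(w),\varphi\rangle=\langle C_\lambda(u^\lambda),\varphi^\lambda\rangle$, Lemma \ref{lem:main} and duality show that
\[
\|G_\lambda(w)\|_{X^{s,-b}}\lesssim_r\lambda^{-c}.
\]
On the other hand, Lemma \ref{lem:fixedtime} gives $\|G_\lambda(w(t))\|_{H^{s,0}}\lesssim\lambda\|w(t)\|_{H^{s,0}}^3$, and hence
\[
\|G_\lambda(w)\|_{X^{s,0}}\lesssim_r\lambda.
\]
By H\"older's inequality, $\|G_\lambda(w)\|_{X^{s,-(1-\theta)b}}\lesssim_r\lambda^{-c(1-\theta)+\theta}$. Fix $\theta>0$ so small that this exponent is negative. Then fix $\frac12<b<\frac1{2-\theta}$ and put $b'=(1-\theta)b$. This proves \eqref{eq:G}.

Each $G_\lambda$ is holomorphic on a ball of $H^{s,0}$. The fixed-time bound above makes it a bounded holomorphic map from our ball to $X^{s,0}=L^2_tH^{s,0}$, and the same is true of $w\mapsto Q_K(w,w)$. By \eqref{eq:G} the integral in \eqref{eq:w} converges in $X^{s,-b'}$, uniformly on the ball. So $\mathcal N$ is bounded and holomorphic.
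\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Let $r$ be a large multiple of $R$, and take $b,b',\rho,K$ from Proposition \ref{prop:nonlinearity}. For complex $u_0$ with $\|u_0\|_{H^{s,0}}<2R$ put $w_0=\Theta(u_0)$, and consider
\begin{equation}\label{eq:duhamel}
w=\psi(t)S(t)w_0+\psi(t/T)\int_0^tS(t-t')\mathcal N(w)(t')\,dt'.
\end{equation}
By Lemma \ref{lem:linear} and the choice of $r$, the first term has $X^{s,b}$ norm at most $r/4$. By Cauchy's estimates, $\mathcal N$ is bounded and Lipschitz on the closed ball of radius $r/2$, with constants depending only on $R$. The factor $T^{1-b-b'}$ in Lemma \ref{lem:linear} then makes the right side of \eqref{eq:duhamel} a contraction of this ball for some $T=T(R)>0$.

The fixed point $w$ is a uniform limit of holomorphic functions of $u_0$, so it is holomorphic in $u_0$. Define
\[
\Phi(u_0)(t)=\Psi_\infty(w(t)),\qquad|t|\leq T.
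\]
This is a bounded holomorphic map into $C([-T,T];H^{s,0})$, hence Lipschitz on the ball of radius $R$. It satisfies $\Phi(u_0)(0)=u_0$. It commutes with complex conjugation, so it sends real data to real functions.

Let $u_0$ be smooth. The map $u_0\mapsto w$ is holomorphic and commutes with translations. So $h\mapsto w(t,\cdot+h)$ is smooth with values in $X^{s,b}$, and therefore $w\in C([-T,T];C^\infty)$. By \eqref{eq:duhamel}, $w$ solves \eqref{eq:w} on $[-T,T]$. Lemma \ref{lem:rewrite} now shows that $\Phi(u_0)$ is the smooth solution of \eqref{eq:KP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Since $s_\alpha<0$, Theorem \ref{thm:main} applies with $s=0$. Real smooth solutions conserve the $L^2$ norm, and by continuity so does $\Phi$. We may therefore iterate with a fixed time step. Analyticity and smoothness are preserved at each step. Being limits in $C_tL^2$ of smooth solutions, these solutions also satisfy \eqref{eq:KP} in the sense of distributions.
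\end{proof}

\section{Smoothing}\label{sec:smoothing}
The estimates above gain a power of $\lambda$, and we can trade part of it for derivatives in $x$.

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Let $u=\Phi(u_0)$, and let $w$ and $w_0$ be as in \eqref{eq:duhamel}. Write
\[
u(t)-S(t)u_0=\big(u(t)-w(t)\big)+\big(w(t)-S(t)w_0\big)+S(t)(w_0-u_0).
\]
Fix $0<\gamma<c$, where $c$ is as in Lemma \ref{lem:fixedtime} and \eqref{eq:G}. We have $u-w=\int_K^\infty B_\lambda(u^\lambda,u^\lambda)\frac{d\lambda}\lambda$. By Lemma \ref{lem:fixedtime} the integrand has $x$-frequencies $O(\lambda^{1/\alpha})$, so it is $O(\lambda^{\gamma-c})$ in $C_tH^{s+\gamma,0}$. This bounds the first term and, at $t=0$, the third.

The function $G_\lambda(w)$ also has $x$-frequencies $O(\lambda^{1/\alpha})$. Indeed, this is true of $C_\lambda(u^\lambda)$, and in the Dyson series for $U_\lambda^{-1}$ every term but the identity is built from the operators $B_\mu(u^\mu,\cdot)$ with $\mu\leq\lambda$. So \eqref{eq:G} gives $\|G_\lambda(w)\|_{X^{s+\gamma,-b'}}\lesssim_R\lambda^{\gamma-c}$. The term $Q_K(w,w)$ has bounded $x$-frequencies. Thus $\mathcal N(w)$ is bounded in $X^{s+\gamma,-b'}$, and Lemma \ref{lem:linear} bounds the second term.
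\end{proof}

\section{Sharpness}\label{sec:sharp}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We may assume that $T\leq1$. For a real trigonometric polynomial $f$ let
\[
u_1=S(t)f,\qquad u_2=\int_0^tS(t-t')Q(u_1,u_1)\,dt',\qquad u_3=2\int_0^tS(t-t')Q(u_1,u_2)\,dt'.
\]
The $L^2$ energy estimate shows that $\Phi(\theta f)=\theta u_1+\theta^2u_2+\theta^3u_3+O(\theta^4)$ in $C_tL^2$ as $\theta\to0$. Hence, if $\Phi$ is $C^j$ with $j\in\{2,3\}$, then
\begin{equation}\label{eq:picard}
\|u_j\|_{C([-T,T];H^{s,0})}\lesssim\|f\|_{H^{s,0}}^j.
\end{equation}
Let $N$ be a large integer.

\textbf{Part I:} Let $\widehat f$ be the indicator function of $\{(\pm N,\eta):|\eta|\leq c_0N^{1/2}\}$, with $c_0$ small. Then $\|f\|_{H^{s,0}}\sim N^{s+1/4}$, and $u_2$ has $x$-frequencies $\pm2N$ only. For $k=(N,\eta)$ with $|\eta|\leq c_0N^{1/2}$,
\[
e^{-iT\omega(k)}\widehat u_3(T,k)=-4iN^2\sum\frac1{\Omega'}\int_0^T\big(e^{-it(\Omega+\Omega')}-e^{-it\Omega}\big)\,dt.
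\]
The sum is over the $\gtrsim N$ triples in the support of $\widehat f$ with $k_1+k_2+k_3=k$, $\xi_1=-N$ and $\xi_2=\xi_3=N$. Here $\Omega=\Omega(k_1,k_2+k_3)$ and $\Omega'=\Omega(k_2,k_3)$.

We have $0<\Omega'\sim N^{\alpha+1}$ and $\Omega+\Omega'=O(c_0^2)$, so each integral has real part at least $T/2$. Thus $|\widehat u_3(T,k)|\gtrsim_TN^{2-\alpha}$, and
\[
\|u_3(T)\|_{H^{s,0}}\gtrsim_TN^{s+9/4-\alpha}\sim N^{2(s_\alpha-s)}\|f\|_{H^{s,0}}^3.
\]
This contradicts \eqref{eq:picard} when $s<s_\alpha$.

\textbf{Part II:} Let $D=N^{\alpha/2}$. For $|\eta|\leq D$ set $\widehat f(\pm1,\eta)=D^{-1/2}$ and $\widehat f(\pm N,\eta)=N^{-s}D^{-1/2}$, and let $\widehat f$ vanish elsewhere. Then $\|f\|_{H^{s,0}}\sim1$. For $k=(N+1,\eta)$ with $|\eta|\leq D$,
\[
e^{-it\omega(k)}\widehat u_2(t,k)=\frac{2(N+1)}{N^sD}\sum\frac{e^{-it\Omega}-1}\Omega.
\]
The sum is over $\gtrsim D$ pairs with $\xi_1=1$ and $\xi_2=N$, and for each of them $0<\Omega\sim N^\alpha$. The average of this expression over $t\in[0,T]$ thus has modulus $\gtrsim N^{1-\alpha-s}$. Therefore
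\[
\|u_2\|_{C([-T,T];H^{s,0})}\gtrsim N^{1-\alpha}D^{1/2}=N^{1-3\alpha/4},
\]
which contradicts \eqref{eq:picard} when $\alpha<4/3$.
\end{proof}

\section{Appendix: The $L^4$ Strichartz Estimate}
We prove Proposition \ref{prop:strichartz} from two decoupling theorems. In both, $F$ is a function on $\R^3$, and $F_\theta$ denotes its Fourier restriction to $\theta\times\R$ for $\theta\subset\R^2$. The first is stated in \cite{GMO} for the unit square, and it extends to any rectangle by an affine map.

\begin{theorem}[\cite{GMO}, Theorem 1.2]\label{thm:GMO}
Let $\phi$ be smooth on a closed rectangle $\mathcal R\subset\R^2$, and let $\varepsilon>0$. There is $A$ such that for each $0<\delta<1/2$ one can find a finite family of sets $\theta\subset\mathcal R$, with overlap $O(\log\frac1\delta)$, such that
\[
\sup_{p,q\in\theta}|\phi(q)-\phi(p)-\nabla\phi(p)\cdot(q-p)|\leq A\delta
\]
for each $\theta$, and
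\begin{equation}\label{eq:decoupling}
\|F\|_{L^4}\lesssim\delta^{-\varepsilon}\Big(\sum_\theta\|F_\theta\|_{L^4}^2\Big)^{1/2}
\end{equation}
for every $F$ with Fourier support in the $\delta$-neighborhood of the graph of $\phi$.
\end{theorem}

The second is the cone decoupling theorem, written after a linear change of variables.

\begin{theorem}[\cite{BD}, Theorem 1.2]\label{thm:cone}
Suppose that $F$ has Fourier support in the $\delta$-neighborhood of the cone $\{\tau=-\eta^2/\xi:\xi\sim1,\ |\eta|\lesssim1\}$. Then \eqref{eq:decoupling} holds when the $\theta$ are the sectors $\{\eta/\xi\in J\}$, with $J$ running over a partition into intervals of length $\sim\delta^{1/2}$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:strichartz}]
Let $f=P_{N,I}f$. Splitting $f$ in two and conjugating, we may assume that $\xi>0$ on the support of $\widehat f$. For $a\in\Z$ we have $\omega(\xi,\eta+a\xi)=\omega(\xi,\eta)-2a\eta-a^2\xi$. So the substitution $\eta\mapsto\eta+a\xi$ changes $S(t)f$ by a measure preserving map of $\T^2$ at each time, and we may assume that $I\subset[-2W,2W]$.

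Fix a Schwartz function $\zeta$ on $\R$ with $|\zeta|\geq1$ on $[0,1]$ and with Fourier support in $[-1,1]$. For large $\varrho$ put
\[
F(t,x,y)=\zeta(t)\zeta(x/\varrho)\zeta(y/\varrho)\,S(t)f(x,y).
\]
By periodicity, $\|F\|_{L^4}\gtrsim\varrho^{1/2}\|S(t)f\|_{L^4([0,1]\times\T^2)}$ and $\|F\|_{L^2}\lesssim\varrho\|f\|_{L^2}$. The Fourier support of $F$ is a union of boxes of volume $O(\varrho^{-2})$, one around each point $(k,\omega(k))$ with $\widehat f(k)\neq0$. For $\varrho$ large it lies in $|\tau-\omega|\leq2$. Let $D=N^{\alpha/2}$.

\textbf{Case I, $W\lesssim D$:} We follow the argument given in \cite{HST} for $\alpha=2$. Rescale $(\xi,\eta,\tau)$ by $(N,ND,N^{\alpha+1})$, which preserves the graph of $\omega$, and apply Theorem \ref{thm:GMO} with $\delta\sim N^{-\alpha-1}$. Bounded $N$ may be ignored. In the original variables, any two points $k,k'$ in the closure of a set $\theta$ satisfy
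\begin{equation}\label{eq:flat}
\omega(k')-\omega(k)-\nabla\omega(k)\cdot(k'-k)=H(\xi,\xi')-\xi'(v(k')-v(k))^2=O(1),
\end{equation}
where $g(\xi)=\xi^{\alpha+1}$ and $H(\xi,\xi')=\int_\xi^{\xi'}(\xi'-t)g''(t)\,dt$. We claim that the closure of $\theta$ contains $O(N^{1/2})$ lattice points.

Let $d=|\xi'-\xi|$. Combining \eqref{eq:flat} with the same relation for $(k',k)$ gives $\xi H(\xi,\xi')-\xi'H(\xi',\xi)=O(N)$. If $\xi<\xi'$ and $\bar\xi$ is their midpoint, the left side equals
\[
\int_\xi^{\xi'}\Big((\xi+\xi')(\bar\xi-t)-\frac{d^2}2\Big)g''(t)\,dt\leq-\frac{d^2}2\int_\xi^{\xi'}g''(t)\,dt,
\]
because $g''$ is increasing. Hence $N^{\alpha-1}d^3\lesssim N$, and $d\lesssim N^{1/3}$.

Now fix $k$ and $\xi'$. By \eqref{eq:flat},
\[
(\eta'-v(k)\xi')^2=\xi'H(\xi,\xi')+O(N),\qquad\xi'H(\xi,\xi')\sim N^\alpha d^2.
\]
This leaves $O(N^{1/2})$ integers $\eta'$ if $d=0$, and $O(1+N^{1-\alpha/2}/d)$ integers if $d\geq1$. Since $\alpha>1$, summing over $d\lesssim N^{1/3}$ proves the claim.

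For $\varrho$ large, the Fourier support of $F_\theta$ thus has measure $O(\varrho^{-2}N^{1/2})$. By Hausdorff-Young, $\|F_\theta\|_{L^4}\lesssim\varrho^{-1/2}N^{1/8}\|F_\theta\|_{L^2}$. Using \eqref{eq:decoupling}, Plancherel and the overlap bound, and renaming $\varepsilon$, we obtain
\[
\|F\|_{L^4}\lesssim\varrho^{1/2}N^{1/8+\varepsilon}\|f\|_{L^2}.
\]

\textbf{Case II, $W\gg D$:} Rescale $(\xi,\eta,\tau)$ by $(N,NW,NW^2)$. Since $|\tau+\eta^2/\xi|\lesssim N^{\alpha+1}$ on the Fourier support of $F$, this support is now within $O(\delta)$ of the cone, with $\delta=(D/W)^2$. Theorem \ref{thm:cone} decouples $F$, at a cost of $W^{2\varepsilon}$, into pieces whose slopes lie in intervals $J$ of length $\sim D$.

Choose the endpoints of these intervals to be irrational. For $\varrho$ large, the piece corresponding to $J$ is then obtained from $P_{N,J}f$ in the same way as $F$ is from $f$. By Case I on each unit time interval and the decay of $\zeta$, its $L^4$ norm is $O(\varrho^{1/2}N^{1/8+\varepsilon}\|P_{N,J}f\|_{L^2})$. Summing the squares and renaming $\varepsilon$ completes the proof.
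\end{proof}

\end{document}
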